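\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,booktabs,mathtools,amssymb,amsthm,enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator*{\pr}{\mathbb{P}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\Var}{Var}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\epsilon}

\title{Optimal Degree Lower Bounds for Planted Clique\\ against Polynomial Threshold Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

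\begin{document}
\maketitle

\begin{abstract}
Much of the evidence that planted clique is hard comes from low-degree polynomials. The known bounds control the mean and variance of such a polynomial. They leave open whether one can detect the clique by comparing the polynomial to a threshold.

We show that one cannot. For every fixed $\gamma>0$, a polynomial threshold function of degree at most $\frac{\gamma^2}{4}\ln^2 n$ has advantage at most $n^{-\Omega(\gamma)}$ in detecting a clique of size $n^{1/2-\gamma}$ planted in $\G(n,1/2)$. The degree is optimal up to a constant factor, and the exponent $1/2$ is optimal. The lower bound follows from a stronger structural theorem: with high probability, \emph{no} change to the edges inside the hidden set alters the sign of the polynomial. We also obtain lower bounds for recovering the clique, for planted subgraphs of sparser graphs, and for planted cliques in hypergraphs, where the degree is again optimal.

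Like Klivans, Stavropoulos and Vasilyan in their work on distribution shift, we control disagreement by squares of polynomials, and transfer the squares from one distribution to the other. To do this locally, we prove a relative anti-concentration inequality on the hypercube with polynomial dependence on the degree, starting from the recent proof of the Gotsman--Linial conjecture.
\end{abstract}

\section{Introduction}

In the planted clique problem \cite{Jer92,Kuc95}, one must distinguish a uniformly random graph on $n$ vertices from a random graph in which $k$ random vertices have been joined into a clique. Exhaustive search succeeds once $k$ is a little larger than $2\log_2 n$, but the known polynomial-time algorithms need $k=\Omega(\sqrt n)$ \cite{AKS98}. The conjecture that this gap is inherent underlies many hardness results in high-dimensional statistics.

A standard way to support such a conjecture is to study low-degree polynomials of the input \cite{BHK19,Hop18,KWB19}. For $k\le n^{1/2-\gamma}$, planting moves the mean of any polynomial of degree $o(\log^2 n)$ by a vanishing fraction of its standard deviation. This does not show that the polynomial is useless as a test. The variance of a polynomial of degree $D$ can come from an event of probability $2^{-\Omega(D)}$, and its typical values can be far smaller than its standard deviation. A small shift in the mean is therefore compatible with a polynomial that is almost always negative on random graphs and almost always positive on planted ones.

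Ruling this out means proving a lower bound against \emph{polynomial threshold functions} (PTFs). This is a recognized open problem in the theory of low-degree algorithms (see \cite{Wei25,DKLP25}). Diakonikolas, Kane, Liu and Pittas \cite{DKLP25} solved it for non-Gaussian component analysis, where the input consists of independent samples and the null distribution is Gaussian. Planted clique has neither feature. To our knowledge, no PTF lower bound was known for it even at degree $\log n$, the degree at which polynomials begin to capture spectral algorithms. We settle the problem for planted clique, up to the optimal degree $\Theta(\log^2 n)$.

\subsection{Our Results}

\paragraph{Testing Setup.} Let $\G_r(n,q)$ be the random $r$-uniform hypergraph on $[n]$ in which each edge is present independently with probability $q$, and let $\G(n,q)=\G_2(n,q)$. We identify a hypergraph with its vector of edge indicators. In a \emph{planted model} we draw $G\sim\G_r(n,q)$ and an independent uniform $k$-subset $K\subseteq[n]$. We then obtain $G'$ by rewriting the edges contained in $K$ according to some rule, which may depend on $G$ and $K$. Planted clique is the rule that includes all of these edges. A PTF of degree $D$ is a function $\ind\{p\ge0\}$, where $p$ is a real polynomial of degree at most $D$ in the edge indicators. We assume nothing about the coefficients or the symmetries of $p$. The \emph{advantage} of a $\{0,1\}$-valued test $f$ is $|\E f(G')-\E f(G)|$.

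\paragraph{Results.} Our main result is the following.

\begin{theorem}[PTF Lower Bound for Planted Clique]\label{thm:main}
Fix $\gamma\in(0,1/2)$, let $n$ be sufficiently large, and let $k\le n^{1/2-\gamma}$. Every PTF of degree at most $\frac{\gamma^2}{4}\ln^2 n$ has advantage at most $n^{-\gamma/16}$ in distinguishing $\G(n,1/2)$ from $\G(n,1/2)$ with a planted $k$-clique.
\end{theorem}

PTFs of degree $O(\log^2 n)$ detect cliques of logarithmic size, and PTFs of degree $1$ detect cliques of size $\omega(\sqrt n)$. So neither the order of the degree nor the exponent $1/2$ can be improved (Proposition~\ref{prop:tight}). Table~\ref{tab} lists further consequences of the same proof.

\begin{table}[ht]
\centering
\begin{tabular}{clll}
\toprule
& \textbf{Task} & \textbf{Null distribution} & \textbf{PTF degree ruled out}\\
\midrule
1 & Detecting a clique & $\G(n,1/2)$ & $(\gamma\ln n/2)^2$\\
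2 & Recovering a clique & $\G(n,1/2)$ & $(\gamma\ln n/2)^2$\\
3 & Detecting a hypergraph clique & $\G_r(n,1/2)$, $r$ fixed & $(\gamma\ln n/r)^{r/(r-1)}$\\
4 & Detecting any planted subgraph & $\G(n,q)$, $q\le1/2$ & $(\gamma\ln n/\ln(e^2/q))^2$\\
\bottomrule
\end{tabular}
\caption{Lower bounds for $k\le n^{1/2-\gamma}$. All rows follow from Corollary~\ref{cor:apps}. The degrees in rows 1 and 3 are optimal up to constant factors.}
\label{tab}
\end{table}

\subsection{Techniques}

\paragraph{Transferring Squares.} The idea of transferring squares appears in the work of Klivans, Stavropoulos and Vasilyan \cite{KSV24} on learning with distribution shift. They need to bound the probability that two classifiers disagree under a new distribution. They sandwich the target between polynomials, bound the disagreement by \emph{squares} of low-degree polynomials, and use moment matching to carry those squares from one distribution to the other.

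This argument cannot give Theorem~\ref{thm:main} as it stands. A PTF of degree $D$ can agree with the parity of $\Omega(D^2)$ bits on most inputs \cite{ABFR94}, so its sandwiching polynomials may need degree $\Omega(D^2)$. The null and planted moments separate at degree $O(\log^2 n)$, so sandwiching the whole PTF stops at $D=O(\log n)$. We sandwich \emph{locally} instead. We fix the edges that are not inside $K$, and trap all remaining values of $p$ in an interval whose length is controlled by a sum of squares. There is one square for each set $U$ of planted vertices, and it can be transferred to the null distribution at a cost of $e^{2\sqrt D}$ per vertex. In return, each vertex contributes a factor of about $k^2/n$. These two factors balance at $D=\Theta(\log^2 n)$.

\paragraph{Relative Anti-Concentration.} The interval determines the sign of $p$ only if it is short compared with the \emph{value} of $p$, which may be tiny or zero. For Gaussian inputs, an inequality of Kane \cite{Kan14} says that the gradient of a polynomial is rarely much larger than its value. On the hypercube this is false: the polynomial $z_1$ vanishes on half of $\{0,1\}^N$ and has derivative $1$. We show that it becomes true if the contribution of each coordinate is capped at $1$. The loss is polynomial in the degree, which matters because a loss of $2^{D}$ would be superpolynomial in $n$.

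\paragraph{From Typical Values to Mean Squares.} The transfer step produces mean squares, while anti-concentration controls only typical values. We connect the two by a second moment argument. If the mean squares are often large on a random set $K$, then the sets $U$ responsible for this are well spread. They provide many nearly independent trials, so the large values also appear in a typical random graph.

\subsection{Related Work}

\paragraph{Lower Bounds for Planted Clique.} Lower bounds are known for the Metropolis process \cite{Jer92}, for statistical query algorithms on a bipartite variant \cite{FGR17}, and for the sum-of-squares hierarchy \cite{BHK19}. Low-degree polynomials have been ruled out in the mean-square sense, both for detection \cite{Hop18} and for recovery \cite{SW22}. Rossman \cite{Ros08} showed that a small constant-depth circuit rarely changes its output when a clique of constant size is planted in a sparse random graph. Our structural theorem has the same form.

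\paragraph{Consequences of Low-Degree Bounds.} Kunisky, Wein and Bandeira \cite{KWB19} rule out polynomial tests that have a gap between the two hypotheses and a false positive rate exponentially small in the degree. Hsieh et al.\ \cite{HKK26} show that low-degree bounds rule out certain symmetric statistics after noise is added. The closest result to ours is that of \cite{DKLP25}. Its proof replaces the independent samples one at a time and uses tools developed for Gaussian pseudorandom generators.

\paragraph{Sensitivity and Restrictions of PTFs.} Gotsman and Linial \cite{GL94} conjectured a bound on the average sensitivity of PTFs, and its asymptotic form was recently proved in \cite{Ope26}. That theorem, stated as Fact~\ref{fact:gl}, is the only non-elementary result we use. Control of all derivatives at a Gaussian point is due to \cite{OST20,KM22}, and we borrow from \cite{KM22} the plan of comparing each order of derivatives with the previous one. The Boolean restriction lemma of \cite{KKL17} loses at least exponentially in the degree. Tail bounds for the sensitivity of the sign of a polynomial are studied in \cite{CST26}; we need bounds for the values of a vector of polynomials.

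\paragraph{Other Borrowed Tools.} We use Peres's reduction from noise sensitivity to average sensitivity \cite{Per04}. Hiding a sensitive coordinate inside random noise is a device from monotonicity testing \cite{KMS18}. Vertex resampling was applied to planted clique in \cite{NR25}. Spread measures, and their use in second moment arguments, come from the study of thresholds \cite{FKNP21,MNSZ22}.

\section{Technical Overview}

\subsection{Polynomials Are Insensitive to Planting}

For integers $r\ge2$, $D\ge1$, $n\ge3$ and $1\le k\le n$, and for $q\in(0,1/2]$, put
\begin{equation}\label{eq:params}
B=\Bigl(e^r\,\frac{1-q}{q}\Bigr)^{D^{1-1/r}},
\qquad
\eps=C_0\,(rD)^5(\ln n)^3\Bigl(\frac{Bk^2}{n}\Bigr)^{1/15},
\end{equation}
where $C_0$ is a large absolute constant. For $\G(n,1/2)$ we have $B=e^{2\sqrt D}$. All our lower bounds come from the next theorem, which is proved in Section~\ref{sec:planting}.

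\begin{theorem}[Insensitivity to Planting]\label{thm:structure}
Let $p$ be a polynomial of degree at most $D$ in the edge indicators, and fix a vertex $o\in[n]$. Let $G\sim\G_r(n,q)$, and let $K$ be an independent uniform $k$-subset of $[n]$ containing $o$. With probability at least $1-\eps$, every hypergraph $G'$ that differs from $G$ only on edges contained in $K$ satisfies
\[
|p(G')-p(G)|\le\tfrac12|p(G)|.
\]
\end{theorem}

In particular, $p(G')$ and $p(G)$ are both positive, both negative or both zero. The vertex $o$ is needed only for the application to recovery.

\begin{corollary}[Detection and Recovery]\label{cor:apps}
The following hold in every planted model.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item Every Boolean function of $s$ PTFs of degree at most $D$ has advantage at most $s\eps$.
\item Let $f_1,\dots,f_n$ be PTFs of degree at most $D$, and let $\widehat K=\{u:f_u(G')=1\}$. Then
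\[
\E|\widehat K\cap K|\le\frac kn\E|\widehat K|+2\eps k.
\]
\end{enumerate}
\end{corollary}

The first term in (b) is the overlap achieved by a random guess of the same size.

\begin{remark}
For $\G(n,1/2)$ we have $\eps=o(1)$ whenever $k\le\sqrt n\,e^{-\sqrt D}/(D\ln n)^{C}$, for a large constant $C$. We have not optimized the exponent $1/15$. The proof uses the fact that planting is confined to a small vertex set, and it does not turn every low-degree bound into a PTF bound.
\end{remark}

\subsection{Relative Anti-Concentration on the Hypercube}

The proof of Theorem~\ref{thm:structure} gives each vertex two independent copies and uses one bit to choose between them. This turns $p$ into a polynomial with one variable per vertex, evaluated at a uniform point of the hypercube. We need to compare its derivatives at that point with its value.

\begin{definition}[Relative Sensitivity]
For a map $F$ from $\{0,1\}^N$ to a Euclidean space, let
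\[
s_F(z)=\sum_{i=1}^N b_i(z)^2,\qquad b_i(z)=\min\Bigl\{1,\frac{|\partial_iF(z)|}{|F(z)|}\Bigr\}.
\]
Here $\partial_iF$ is the discrete derivative, $0/0=0$, and $a/0=\infty$ for $a>0$.
\end{definition}

\begin{theorem}[Relative Anti-Concentration]\label{thm:tail}
Let $F$ be a vector-valued polynomial of degree at most $m$ on $\{0,1\}^N$, where $m\ge1$ and $N\ge2$. For uniform $z$ and every $T>0$,
\[
\pr[s_F(z)\ge T]\le Cm^3(\ln N)^3\,T^{-1/4}.
\]
\end{theorem}

We first show that every vector of low-degree polynomials is stable under noise, relative to its own length. We apply this both to $F$ and to a random part of its gradient. Suppose that many coordinates are sensitive at $z$. Since the gradient is stable, a typical one of them is still sensitive after the noise. But the noise hides one additional flip among so many coordinates, so this contradicts the stability of $F$.

Because Theorem~\ref{thm:tail} allows vector values, it can be iterated. Given sets $R_1,\dots,R_m\subseteq[N]$, call $U=\{u_1<\dots<u_j\}$ \emph{captured} if $1\le j\le m$ and $u_l\in R_l$ for all $l\le j$.

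\begin{corollary}[Restriction Lemma]\label{cor:restriction}
Let $P$ be a real polynomial of degree at most $m$ on $\{0,1\}^N$, where $m\ge1$ and $N\ge2$. Let $z$ be uniform, and let each of $R_1,\dots,R_m$ contain each coordinate with probability $\delta\in(0,1)$, all independently. Then
\[
\pr\Bigl[\sum_{U\text{ captured}}(\partial_UP(z))^2>P(z)^2\Bigr]\le Cm^4(\ln N)^3\,\delta^{1/5}.
\]
\end{corollary}

Both statements are proved in Section~\ref{sec:cube}.

\section{Notation and Basic Definitions}

The letter $C$ denotes an absolute constant that may change between occurrences. We write $|\cdot|$ for the Euclidean norm and for cardinality. A \emph{$\delta$-random} subset contains each element independently with probability $\delta$. We identify subsets of $[N]$ with points of $\{0,1\}^N$, write $\oplus$ for addition modulo $2$, and write $z^i$ for $z$ with coordinate $i$ flipped.

A vector-valued polynomial of degree at most $m$ is a finite tuple of real polynomials of degree at most $m$. Its derivative $\partial_iF(z)$ is the value of $F$ with $z_i$ set to $1$ minus the value with $z_i$ set to $0$. Thus $|\partial_iF(z)|=|F(z^i)-F(z)|$, and $\partial_iF$ has degree at most $m-1$. We put $\partial_U=\prod_{i\in U}\partial_i$ and $\nabla_AF=(\partial_iF)_{i\in A}$.

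\paragraph{Average Sensitivity.} The theorem of \cite{Ope26} says that a PTF of degree at most $d$ in $M$ variables has average sensitivity at most $8d\sqrt M$. We use it in the following form.

\begin{fact}[\cite{Ope26}]\label{fact:gl}
Let $g$ be a real polynomial of degree at most $d$ on $\{0,1\}^M$. For independent uniform $z\in\{0,1\}^M$ and $i\in[M]$,
\[
\pr\bigl[\ind\{g(z)\ge0\}\ne\ind\{g(z^i)\ge0\}\bigr]\le 8d/\sqrt M.
\]
\end{fact}

Applying this to $-g$ gives the same bound for the condition $g>0$.

\section{Relative Anti-Concentration}\label{sec:cube}

\subsection{Noise Stability of Values}

Fact~\ref{fact:gl} concerns signs, and we need a statement about values. A union bound over thresholds does not suffice, because the values of a polynomial can range over very many scales. We use induction on the degree, and apply thresholds only to a ratio whose range is bounded.

\begin{lemma}[Relative Noise Stability]\label{lem:stable}
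Let $F$ be a vector-valued polynomial of degree at most $m$ on $\{0,1\}^N$, where $m\ge1$. Let $M\ge2$ be an integer and let $\theta\in(0,1]$. If $z$ is uniform and $\eta$ is an independent $(1/M)$-random set, then
\[
\pr\bigl[|F(z\oplus\eta)-F(z)|>\theta|F(z)|\bigr]\le\frac{Cm^3\ln M}{(\theta\sqrt M)^{1/2}}.
\]
\end{lemma}

\begin{proof}
Put $\kappa=16m/\sqrt M$, the bound in Fact~\ref{fact:gl} for degree $2m$. We may assume $\kappa\le\theta$, since otherwise the claimed bound exceeds $1$.

\paragraph{Reduction to one flip.} Choose $x\in\{0,1\}^N$ and $h:[N]\to[M]$ uniformly. For $w\in\{0,1\}^M$ let $\pi(w)=x\oplus(w_{h(1)},\dots,w_{h(N)})$. The polynomial $F\circ\pi$ has degree at most $m$. For uniform $w$ and $i\in[M]$, the pair $(\pi(w),\pi(w^i))$ is distributed as $(z,z\oplus\eta)$. It therefore suffices to prove the bound for polynomials on $\{0,1\}^M$, with $z\oplus\eta$ replaced by $z^i$ for a uniform $i\in[M]$.

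\paragraph{Length.} Put $\xi=\theta/(4m)$ and $s=\lceil\kappa^{-1/2}\rceil$. For $0\le\ell\le m$ define
\[
\alpha_\ell=\sup_F\ \pr_{z,i}\bigl[|F(z^i)|>e^{\ell\xi}|F(z)|\bigr],
\]
where $F$ ranges over all vector-valued polynomials of degree at most $\ell$ on $\{0,1\}^M$. Then $\alpha_0=0$. We claim that for $1\le\ell\le m$,
\begin{equation}\label{eq:recursion}
\alpha_\ell\le\alpha_{\ell-1}+\frac1s+s\kappa+\Bigl(\frac{\ln(5s/\xi)}{\xi}+2\Bigr)\kappa.
\end{equation}

Fix $F$ of degree at most $\ell$, and let $\mathcal U(z)=\{i:|F(z^i)|>e^{\ell\xi}|F(z)|\}$. Draw $j_1,\dots,j_s\in[M]$ uniformly, independently of each other and of $(z,i)$. Define
\[
Q(z)=\bigl(\partial_{j_1}F(z),\dots,\partial_{j_s}F(z)\bigr),\qquad
H(z)=\bigl(F(z),F(z^{j_1}),\dots,F(z^{j_s})\bigr).
\]
These polynomials have degrees at most $\ell-1$ and $\ell$. We discard three events.
\begin{enumerate}[label=(\roman*)]
\item We have $i\in\mathcal U(z)$, but no $j_l$ lies in $\mathcal U(z)$. Given $z$, this has probability $u(1-u)^s\le1/s$, where $u=|\mathcal U(z)|/M$.
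\item We have $i\in\mathcal U(z)$, but $i\notin\mathcal U(z^{j_l})$ for some $l$. For fixed $i$, the condition $i\in\mathcal U(z)$ says that $|F(z^i)|^2-e^{2\ell\xi}|F(z)|^2$ is positive. This is a polynomial of degree at most $2m$ in $z$. By Fact~\ref{fact:gl}, the event has probability at most $s\kappa$.
\item For some multiple $g$ of $\xi$ in the interval $[\ln\frac{\xi}{3\sqrt s}-\xi,\ \ln\sqrt{2s}\,]$, the polynomial $|Q|^2-e^{2g}|H|^2$ is nonnegative at $z$ and negative at $z^i$. There are at most $\ln(5s/\xi)/\xi+2$ such $g$. Conditionally on $j_1,\dots,j_s$, each contributes probability at most $\kappa$.
\end{enumerate}

Suppose that $i\in\mathcal U(z)$ and none of these events occurs. Since (ii) fails,
\begin{equation}\label{eq:H}
|H(z^i)|>e^{\ell\xi}|H(z)|.
\end{equation}
Since (i) fails, some $j_l$ lies in $\mathcal U(z)$. Hence $|Q(z)|\ge|F(z^{j_l})|-|F(z)|>\xi|F(z)|$, and in particular $Q(z)\neq0$. By the triangle inequality,
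\[
|H(z)|\le\sqrt{s+1}\,|F(z)|+|Q(z)|\le\frac{3\sqrt s}{\xi}|Q(z)|,
\qquad |Q(z)|\le\sqrt{2s}\,|H(z)|.
\]
Let $g$ be the largest multiple of $\xi$ with $e^g\le|Q(z)|/|H(z)|$. The last display shows that $g$ lies in the interval of (iii). Since (iii) fails, \eqref{eq:H} gives
\[
|Q(z^i)|\ge e^g|H(z^i)|>e^{g+\ell\xi}|H(z)|\ge e^{(\ell-1)\xi}|Q(z)|.
\]
Conditionally on $j_1,\dots,j_s$, this has probability at most $\alpha_{\ell-1}$. This proves \eqref{eq:recursion}.

We have $1/s+s\kappa\le3\sqrt\kappa$. The assumption $\kappa\le\theta$ gives $1/\xi\le\sqrt M$, and so $\ln(5s/\xi)\le C\ln M$. Summing \eqref{eq:recursion} over $\ell$ yields
\[
\alpha_m\le C\Bigl(\frac{m^{3/2}}{M^{1/4}}+\frac{m^3\ln M}{\theta\sqrt M}\Bigr)\le\frac{Cm^3\ln M}{(\theta\sqrt M)^{1/2}}.
\]
Now let $F$ have degree at most $m$. The pair $(z,z^i)$ is exchangeable. So, except with probability $2\alpha_m$, the lengths $|F(z)|$ and $|F(z^i)|$ are within a factor $e^{\theta/4}$ of each other. In that case they differ by at most $\frac\theta2|F(z)|$, and either both vanish or neither does.

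\paragraph{Direction.} Let $\phi$ be the angle between $F(z)$ and $F(z^i)$, with $\phi=0$ if either vector is zero. For a standard Gaussian vector $v$, the hyperplane orthogonal to $v$ separates two nonzero vectors at angle $\phi$ with probability $\phi/\pi$. Applying Fact~\ref{fact:gl} to $\langle v,F\rangle$ and averaging over $v$ gives $\E\phi\le\pi\kappa$. Thus
\[
\pr[\phi>\theta/2]\le\frac{2\pi\kappa}{\theta}\le \frac{Cm}{(\theta\sqrt M)^{1/2}}.
\]
The lemma follows, because $|F(z^i)-F(z)|\le\bigl||F(z^i)|-|F(z)|\bigr|+\phi\,|F(z)|$.
\end{proof}

\subsection{Tail of the Relative Sensitivity}

\begin{proof}[Proof of Theorem~\ref{thm:tail}]
Let $L=1+\lfloor\log_2N\rfloor$ be the number of powers of two in $[1,N]$, and put $T'=T/L$. We may assume $T'\ge2$, since otherwise the claimed bound exceeds $1$.

\paragraph{Choosing a scale.} Given $z$, list the coordinates as $(1),\dots,(N)$ in order of decreasing $|\partial_iF(z)|$. Grouping the positions into dyadic intervals gives $s_F(z)\le\sum_t t\,b_{(t)}^2$, where $t$ ranges over the powers of two in $[1,N]$. Let $E_t$ be the set of $z$ such that $s_F(z)\ge T$ and $t$ maximizes $t\,b_{(t)}^2$ among these powers. On $E_t$ we have $t\,b_{(t)}^2\ge T'$, so $E_t$ is empty unless $t\ge T'$.

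Fix $t\ge T'$ and $z\in E_t$. Let $I=\{(1),\dots,(t)\}$ and $a=|\partial_{(t)}F(z)|$. Then
\begin{equation}\label{eq:a}
a>0,\qquad a\ge b_{(t)}|F(z)|\ge\sqrt{T'/t}\;|F(z)|.
\end{equation}
For a power of two $t'$ with $2t\le t'\le N$, maximality gives $b_{(t')}<1$. Hence
\[
t'|\partial_{(t')}F(z)|^2=t'b_{(t')}^2|F(z)|^2\le t\,b_{(t)}^2|F(z)|^2\le ta^2.
\]
Grouping the positions as before, we obtain
\begin{equation}\label{eq:rest}
\sum_{j\notin I}|\partial_jF(z)|^2\le Lta^2.
\end{equation}

\paragraph{Two stability events.} Let $A$ and $\eta$ be independent $(1/t)$-random subsets of $[N]$. Put $\theta_1=\frac15\sqrt{T'/t}$ and $\theta_2=1/(2\sqrt{5L})$. Both numbers lie in $(0,1]$ and do not depend on $z$. For every $z$ define
\begin{align*}
\beta_1(z)&=\pr_\eta\bigl[|F(z\oplus\eta)-F(z)|>\theta_1|F(z)|\bigr],\\
\beta_2(z)&=\pr_{A,\eta}\bigl[|\nabla_AF(z\oplus\eta)-\nabla_AF(z)|>\theta_2|\nabla_AF(z)|\bigr].
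\end{align*}
We claim that $\beta_1(z)+\beta_2(z)\ge1/20$ for every $z\in E_t$.

Condition on $|A\cap I|=1$, an event of probability $(1-1/t)^{t-1}\ge1/3$. Let $i$ be the element of $A\cap I$. It is uniform in $I$ and independent of $\eta$ and $A\setminus I$, whose laws are unchanged. Consider the following four statements:
\begin{enumerate}[label=(\alph*)]
\item $|\nabla_{A\setminus I}F(z)|^2\le4La^2$;
\item $|\nabla_AF(z\oplus\eta)-\nabla_AF(z)|\le\theta_2|\nabla_AF(z)|$;
\item $|F(z\oplus\eta)-F(z)|\le\theta_1|F(z)|$;
\item $|F(z\oplus\eta^i)-F(z)|\le\theta_1|F(z)|$.
\end{enumerate}
They cannot all hold. Since $|\partial_iF(z)|\ge a$, statement (a) gives $|\nabla_AF(z)|\le\sqrt{5L}\,|\partial_iF(z)|$. Then (b) gives $|\partial_iF(z\oplus\eta)|\ge|\partial_iF(z)|/2\ge a/2$. But (c), (d) and \eqref{eq:a} give $|\partial_iF(z\oplus\eta)|\le2\theta_1|F(z)|\le2a/5$.

Under the conditioning, (a) fails with probability at most $1/4$, by \eqref{eq:rest} and Markov's inequality. Statement (b) fails with probability at most $3\beta_2(z)$, and (c) fails with probability $\beta_1(z)$. For (d), the law of $\eta^i$ has density
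\[
\frac1t\sum_{j\in I}\psi(\eta_j),\qquad\psi(1)=t-1,\quad\psi(0)=\frac1{t-1},
\]
with respect to the law of $\eta$. The variables $\psi(\eta_j)$ are independent, with mean $1$ and second moment at most $t$. The density therefore has second moment at most $2$. By Cauchy--Schwarz, (d) fails with probability at most $\sqrt{2\beta_1(z)}$. Altogether,
\[
\tfrac34\le3\beta_2(z)+\beta_1(z)+\sqrt{2\beta_1(z)},
\]
which proves the claim.

\paragraph{Averaging.} Apply Lemma~\ref{lem:stable} with $M=t$ to $F$, and to $\nabla_AF$ for each fixed $A$. Since $t\ge T'$, both $\theta_1\sqrt t$ and $\theta_2\sqrt t$ are at least $\frac15\sqrt{T'/L}$. Hence
\[
\pr[z\in E_t]\le20\E_z[\beta_1(z)+\beta_2(z)]\le Cm^3L\,(T'/L)^{-1/4}=Cm^3L^{3/2}\,T^{-1/4}.
\]
Summing over the $L$ values of $t$ proves the theorem.
\end{proof}

\subsection{Higher Derivatives}

\begin{proof}[Proof of Corollary~\ref{cor:restriction}]
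Let $F$ be a vector-valued polynomial of degree at most $m$, and let $R$ be $\delta$-random. If $|\nabla_RF(z)|^2>\frac12|F(z)|^2$, then $\sum_{i\in R}b_i(z)^2>\frac12$. Given $z$, this has probability at most $2\delta s_F(z)$ by Markov's inequality. Theorem~\ref{thm:tail} with $T=\delta^{-4/5}$ now gives
\begin{equation}\label{eq:onestep}
\pr_{z,R}\bigl[|\nabla_RF(z)|^2>\tfrac12|F(z)|^2\bigr]\le\pr[s_F(z)\ge T]+2\delta T\le Cm^3(\ln N)^3\delta^{1/5}.
\end{equation}
Put $F_0=P$ and $F_j=\nabla_{R_j}F_{j-1}$. The polynomial $F_{j-1}$ is independent of $(z,R_j)$, so \eqref{eq:onestep} applies at each step. Outside an event of probability $Cm^4(\ln N)^3\delta^{1/5}$, we have $|F_j(z)|^2\le2^{-j}P(z)^2$ for all $j\le m$. The derivatives $\partial_UP$ with $U$ captured and $|U|=j$ are distinct entries of $F_j$. Summing over $j$ finishes the proof.
\end{proof}

\section{Insensitivity to Planting}\label{sec:planting}

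\subsection{A Transfer Lemma for Squares}

The next lemma plays the role that the transfer lemma has in \cite{KSV24}. It bounds the growth of a mean square when the edges inside a vertex set are given arbitrary values.

\begin{lemma}[Transfer Lemma]\label{lem:transfer}
Let $y\sim\G_r(n,q)$, and let $f$ be a polynomial of degree at most $D$ in $y$. Let $J$ be a set of $j+1$ vertices, where $j\ge0$, and let $y_J$ denote the indicators of the edges contained in $J$. For every value $y'$ of $y_J$,
\[
\E[f(y)^2\mid y_J=y']\le B^j\,\E[f(y)^2].
\]
\end{lemma}

\begin{proof}
If $j=0$, then $J$ contains no edges and there is nothing to prove. Otherwise $J$ contains $\binom{j+1}{r}\le j^r$ edges. By fixing the other variables and averaging at the end, we may assume that $f$ depends only on $y_J$.

Expand $f$ in the orthonormal basis $\chi_H=\prod_{e\in H}(y_e-q)/\sqrt{q(1-q)}$, where $H$ ranges over sets of at most $D$ edges inside $J$. By Cauchy--Schwarz,
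\[
f(y')^2\le\E[f^2]\sum_H\chi_H(y')^2.
\]
Put $\lambda=jD^{1-1/r}$. Then $|H|\le\min\{D,j^r\}\le\lambda$, so each term of the sum is at most $((1-q)/q)^{\lambda}$. If $j^r\le D$, the number of terms is at most $2^{j^r}\le2^\lambda$. Otherwise put $u=j/D^{1/r}>1$. The number of terms is then at most
\[
(ej^r/D)^D=e^{D(1+r\ln u)}\le e^{rDu}=e^{r\lambda}.
\]
In both cases the sum is at most $B^j$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:structure}}

Put $V=[n]\setminus\{o\}$, and set
\[
m=rD,\qquad\rho=\frac kn,\qquad\delta=\Bigl(\frac{16mBk^2}{n}\Bigr)^{1/3}.
\]
We may assume $\delta<1$, since otherwise $\eps\ge1$. The choice of $\delta$ ensures that
\begin{equation}\label{eq:delta}
\frac{B\rho}{\delta^2}\le\frac{B\rho k}{\delta^2}=\frac{\delta}{16m}.
\end{equation}
Say that $(G,K)$ \emph{fails} if the conclusion of the theorem is false for this pair. We first take $K=S\cup\{o\}$ with $S$ a $\rho$-random subset of $V$, and return to sets of fixed size at the end.

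\paragraph{Doubling the vertices.} Give each $u\in V$ two copies $(u,0)$ and $(u,1)$, and keep a single copy of $o$. Let $\Gamma$ be a random hypergraph on the copies, independent of $S$. Each $r$-set of copies of distinct vertices is an edge of $\Gamma$ independently with probability $q$. For $z\in\{0,1\}^V$, let $\Gamma_z$ be the hypergraph on $[n]$ induced by $o$ and the copies $(u,z_u)$. Each $\Gamma_z$ has law $\G_r(n,q)$. We may therefore take $G=\Gamma_S$, which is independent of $S$.

Each edge indicator of $\Gamma_z$ depends on at most $r$ bits of $z$. So for fixed $\Gamma$, the function $P(z)=p(\Gamma_z)$ has degree at most $m$. Write
\[
P(z)=\sum_{U\subseteq V,\ |U|\le m}c_U\prod_{u\in U}z_u,
\qquad
c_U=\partial_UP(0)=\sum_{W\subseteq U}(-1)^{|U\setminus W|}\,p(\Gamma_W).
\]
Below, sums over $U$ include only sets with $1\le|U|\le m$.

Let $R_1,\dots,R_m$ be $\delta$-random subsets of $V$, independent of each other and of everything else. Define the event
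\[
\mathcal F=\Bigl\{\sum_{U\text{ captured}}c_U^2>c_\emptyset^2\Bigr\}.
\]
For any $z$, exchanging the two copies of each $u$ with $z_u=1$ preserves the law of $\Gamma$. It replaces $P(\cdot)$ by $P(z\oplus\cdot)$, and hence replaces $c_U$ by $\pm\partial_UP(z)$ and $c_\emptyset$ by $P(z)$. Averaging over $z$ and applying Corollary~\ref{cor:restriction} for each $\Gamma$, we get
\begin{equation}\label{eq:F}
\pr[\mathcal F]\le Cm^4(\ln n)^3\delta^{1/5}.
\end{equation}

\paragraph{The local sandwich.} Write $\Gamma=(x,y)$. Here $y$ consists of the edge indicators among $o$ and the copies $(u,1)$, and $x$ consists of all the others. The coefficient $c_\emptyset$ depends only on $x$. For fixed $x$, the coefficient $c_U$ is a polynomial of degree at most $D$ in $y$, and it involves only edges inside $U\cup\{o\}$. Define the following functions of $x$:
\[
a_U=\E_y[c_U^2],\qquad w_U=(Bk/\delta)^{|U|}a_U.
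\]
Define also
\[
Z=\sum_{U\subseteq S}w_U,\qquad \Lambda=\sum_{U\subseteq S}(\delta/k)^{|U|}.
\]

Every $G'$ that differs from $G=\Gamma_S$ only inside $S\cup\{o\}$ is obtained by keeping $x$ and replacing $y$ by some $y'$. Lemma~\ref{lem:transfer} gives $c_U(x,y')^2\le B^{|U|}a_U$. By Cauchy--Schwarz, every such $G'$, including $G$ itself, satisfies
\begin{equation}\label{eq:sandwich}
|p(G')-c_\emptyset|\le\sum_{U\subseteq S}\bigl(B^{|U|}a_U\bigr)^{1/2}\le\sqrt{\Lambda Z}.
\end{equation}
Suppose that $\Lambda\le1/25$ and $Z\le c_\emptyset^2$. Then \eqref{eq:sandwich} gives $|p(G)|\ge\frac45|c_\emptyset|$ and $|p(G')-p(G)|\le\frac25|c_\emptyset|$, so $(G,K)$ does not fail. Moreover $\E \Lambda\le(1+\delta/n)^n-1\le2\delta$. By Markov's inequality,
\begin{equation}\label{eq:fail}
\pr[(G,K)\text{ fails}]\le50\delta+\pr[Z>c_\emptyset^2].
\end{equation}
Call $x$ \emph{bad} if $\pr_S[Z>c_\emptyset^2]\ge\delta$. We will show that
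\begin{equation}\label{eq:goal}
\pr[\mathcal F\mid x]\ge\tfrac12\qquad\text{for every bad }x.
\end{equation}

\paragraph{A spread measure.} Fix a bad $x$, and let $\mathcal E$ be the event $Z>c_\emptyset^2$. It depends only on $S$, and $Z>0$ on it. Define
\[
\nu(U)=\E_S\Bigl[\ind\{U\subseteq S\}\,\frac{w_U}{Z}\Bigm|\mathcal E\Bigr].
\]
This is a probability measure on the sets $U$ with $1\le|U|\le m$ and $a_U>0$. For every $J\subseteq V$ we have $\pr[J\subseteq S\mid\mathcal E]\le\rho^{|J|}/\delta$. Consequently,
\begin{equation}\label{eq:spread}
\sum_{U\supseteq J}\nu(U)\le\frac{\rho^{|J|}}{\delta},
\qquad
c_\emptyset^2\,\nu(U)\le\frac{\rho^{|U|}w_U}{\delta}.
\end{equation}

\paragraph{The second moment.} With $x$ still fixed, let $y$ and $R_1,\dots,R_m$ vary. For $U$ in the support of $\nu$, put
\[
X_U=\frac{\ind\{U\text{ captured}\}}{\delta^{|U|}}\cdot\frac{c_U^2}{a_U},
\qquad Y=\sum_U\nu(U)X_U.
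\]
The two factors of $X_U$ are independent and have mean $1$. Hence $\E Y=1$.

Take two sets $U,U'$ in the support of $\nu$, and let $J=U\cap U'$. Each capture event is a conjunction of independent conditions of the form $u\in R_l$, and the two events share at most $|J|$ conditions. So the product of the first factors of $X_U$ and $X_{U'}$ has mean at most $\delta^{-|J|}$. The second factors are independent given $y_{J\cup\{o\}}$. By Lemma~\ref{lem:transfer}, the conditional mean of $c_U^2/a_U$ is always at most $B^{|J|}$. So their product has mean at most $B^{|J|}$. We conclude that
\[
\E[X_UX_{U'}]\le(B/\delta)^{|U\cap U'|}.
\]
In particular, disjoint pairs add nothing to the variance. By the first inequality in \eqref{eq:spread}, and then by \eqref{eq:delta},
\[
\Var Y\le\sum_U\nu(U)\sum_{\emptyset\ne J\subseteq U}\Bigl(\frac B\delta\Bigr)^{|J|}\frac{\rho^{|J|}}\delta
\le\frac{(1+B\rho/\delta)^m-1}{\delta}
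\le\frac{2mB\rho}{\delta^2}\le\frac18.
\]
Chebyshev's inequality gives $\pr[Y\ge1/2]\ge1/2$.

On the other hand, suppose that $\mathcal F$ does not occur. If $c_\emptyset=0$, then $c_U=0$ for every captured $U$, and so $Y=0$. If $c_\emptyset\ne0$, then the second inequality in \eqref{eq:spread} and \eqref{eq:delta} give
\[
c_\emptyset^2\,Y\le\frac1\delta\sum_{U\text{ captured}}\Bigl(\frac{B\rho k}{\delta^2}\Bigr)^{|U|}c_U^2
\le\frac1{16}\sum_{U\text{ captured}}c_U^2\le\frac{c_\emptyset^2}{16}.
\]
In both cases $Y<1/2$. Thus $Y\ge1/2$ implies $\mathcal F$, which proves \eqref{eq:goal}.

\paragraph{Conclusion.} By \eqref{eq:goal}, $x$ is bad with probability at most $2\pr[\mathcal F]$. Together with \eqref{eq:F} and \eqref{eq:fail}, this gives
\[
\pr[(G,S\cup\{o\})\text{ fails}]\le51\delta+2\pr[\mathcal F]\le Cm^4(\ln n)^3\delta^{1/5}\le\frac\eps2,
\]
provided $C_0$ is large enough.

It remains to fix the size of $K$. Failure is preserved when $K$ is enlarged, so the failure probability given $|S|=j$ is nondecreasing in $j$. The size $|S|$ is binomial with mean $k(n-1)/n\ge k-1$. A binomial variable is at least the integer part of its mean with probability at least $1/2$, so $\pr[|S|\ge k-1]\ge1/2$. The failure probability given $|S|=k-1$ is therefore at most $\eps$. Under this conditioning, $S\cup\{o\}$ is a uniform $k$-set containing $o$. \qed

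\section{Lower Bounds and Their Optimality}

\subsection{Detection and Recovery}

\begin{proof}[Proof of Corollary~\ref{cor:apps}]
Let $f$ be a PTF of degree at most $D$. Theorem~\ref{thm:structure} gives
\[
\pr[f(G')\ne f(G)\mid o\in K]\le\eps\qquad\text{for every }o\in[n].
\]
Averaging over $o$ gives $\pr[f(G')\ne f(G)]\le\eps$. Part (a) follows by a union bound.

For (b), recall that $G$ is independent of $K$. The two bounds above give
\[
\E[f_u(G')\mid u\in K]\le\E f_u(G)+\eps\le\E f_u(G')+2\eps.
\]
Multiply by $\pr[u\in K]=k/n$ and sum over $u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Table~\ref{tab}]
In each row of the table, the bound on $D$ gives $B\le n^\gamma$ and $D=O(\ln^2n)$. Since $k^2/n\le n^{-2\gamma}$, equation \eqref{eq:params} gives $\eps=O((\ln n)^{13}\,n^{-\gamma/15})$. This is at most $n^{-\gamma/16}$ for large $n$. Now apply Corollary~\ref{cor:apps}.
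\end{proof}

\subsection{Matching Upper Bounds}

Two standard tests show that the range of Theorem~\ref{thm:main} cannot be substantially enlarged.

\begin{proposition}\label{prop:tight}
Fix $r\ge2$, and consider a $k$-clique planted in $\G_r(n,1/2)$. There is a constant $C_r$ such that some PTF has advantage $1-o(1)$ in each of the following cases.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item The degree is at most $C_r(\ln n)^{r/(r-1)}$, and $k\ge C_r(\ln n)^{1/(r-1)}$.
\item The degree is $1$, and $k/\sqrt n\to\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (a), let $s\ge r$ be the least integer with $\binom sr\ge2s\log_2n$. Then $s=O_r((\ln n)^{1/(r-1)})$. The number of $s$-cliques is a polynomial of degree $\binom sr$. It is at least $1$ in the planted model when $k\ge s$. Under the null distribution it is nonzero with probability at most $n^s2^{-\binom sr}\le n^{-s}$. Compare it to the threshold $1/2$.

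For (b), planting raises the expected number of edges by $\frac12\binom kr=\omega(n^{r/2})$. The standard deviation is at most $n^{r/2}$ under both distributions. Threshold halfway between the two means and apply Chebyshev's inequality.
\end{proof}

\end{document}
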